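\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{The analyticity of the drift on Teichm\"uller space and Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random product of mapping classes, or of outer automorphisms of a free group, stretches curves at an exponential rate. This rate is the drift of the random walk on Teichm\"uller space or on Outer space. We prove that for non-elementary walks with finite support, and more generally with an exponential moment, it is a real analytic function of the probabilities. For an arbitrary finite symmetric set of mapping classes it is the maximum of finitely many analytic functions. The proof enlarges the incidence matrices of the generators to a representation on a Banach space which accounts for cancellation. In this representation the norm measures stretching, and high powers of pseudo-Anosov and fully irreducible classes are close to rank one. Negative curvature alone does not give the result: we construct a hyperbolic metric on a free group whose drift is not three times differentiable.
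\end{abstract}

\section{Introduction}
The topological entropy of a pseudo-Anosov mapping class is the exponential rate at which its iterates stretch curves. If a new mapping class is drawn at random at each step, curves are still stretched at a definite rate. The same holds for conjugacy classes under random automorphisms of a free group (\cite{Kar}, \cite{Hor}). This rate is a nonlinear version of the top Lyapunov exponent of a random matrix product, and we study how it depends on the probabilities.

Let $G$ be either $\Mod(S)$, where $S$ is an orientable hyperbolic surface of finite type other than the thrice-punctured sphere, or $\Out(F_n)$ with $n\geq3$. Let $d(g)$ be the distance from a base point to its image under $g$, in the Teichm\"uller metric or in the Lipschitz metric of Outer space, respectively. Given a finite or countable family $(g_a)_{a\in A}$ in $G$ and a probability vector $p=(p_a)$, let $Z_k$ be the product of $k$ members of the family chosen independently according to $p$. The \emph{drift} is
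\[
\Lambda(p)=\lim_{k\to\infty}\frac{\Ex\, d(Z_k)}{k}.
\]
For a finite symmetric family generating a non-elementary subgroup, Dahmani and Horbez \cite{DH} showed that the entropy of $Z_k$ divided by $k$ tends almost surely to $\Lambda(p)$. Thus when the $g_a$ are motions of stirring rods, $\Lambda(p)$ is the entropy per move of a random stirring protocol.

For matrices, analyticity of the top exponent was proved by Ruelle \cite{Rue} under a cone condition. Peres \cite{Per} proved analyticity in the probabilities when the exponent is simple. The regularity of drift and entropy on groups has been studied extensively (see \cite{EK}). The drift in a word metric is analytic on free groups \cite{Led}, on surface groups \cite{HMM}, and, by a theorem of Gou\"ezel \cite{Gou1}, on all hyperbolic groups. Much less is known for our two groups. Masai \cite{Mas} proved continuity of the Teichm\"uller drift. Mathieu and Sisto \cite{MS} obtained Lipschitz continuity and first derivatives of the drift from deviation inequalities, which they proved for acylindrical actions. Choi \cite{Choi} proved such inequalities in a setting which includes Teichm\"uller space and Outer space. To our knowledge, analyticity has remained open for both spaces, apart from cases which reduce to matrices.

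Call the family \emph{non-elementary} if the semigroup it generates contains two independent pseudo-Anosov, respectively fully irreducible, elements (see \S\ref{indep}). We prove the following.

\begin{theorem}\label{main}
Let $(g_a)_{a\in A}$ be a non-elementary family in $\Mod(S)$ or $\Out(F_n)$. Suppose that all $p_a>0$ and that
\begin{equation}\label{moment}
\sum_a p_a\,e^{\tau(d(g_a)+d(g_a^{-1}))}<\infty\quad\text{for some }\tau>0 .
\end{equation}
Then there are $\epsilon>0$ and a bounded holomorphic function on
\[
U_\epsilon=\Big\{z\in\mathbb C^A:\ \sum_a\frac{|z_a-p_a|^2}{p_a}<\epsilon,\quad \sum_a z_a=1\Big\}
\]
which equals $\Lambda$ at every probability vector in $U_\epsilon$. In particular, if $A$ is finite, then $\Lambda$ is real analytic on the open simplex of positive probability vectors.
\end{theorem}

Some hypothesis on the family is needed. For a pseudo-Anosov class of dilatation $\lambda$ and its inverse, the drift is $|p_1-p_2|\log\lambda$. For symmetric sets of mapping classes, corners of this kind are the only obstruction.

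\begin{theorem}\label{reducible}
Let $(g_a)_{a\in A}$ be a finite family in $\Mod(S)$ such that the semigroup it generates is a group. On the open simplex, $\Lambda$ is the maximum of finitely many real analytic functions.
\end{theorem}

Our starting point is the method of Boyland and Harrington \cite{BH}. They treat the maximal entropy per generator as a nonlinear generalized spectral radius, and estimate it using the incidence matrices of the generators. An incidence matrix ignores cancellation, and so gives only an upper bound. To study regularity we need an equality. Incidence matrices act on letter counts, which are additive on reduced products. In \S\ref{free} we use instead all functions which are additive up to a bounded error. On these the automorphism group really acts, with norms comparable to the stretching. Moreover, the cancellation caused by any one automorphism involves only finitely many values of the function, which forces high powers of a fully irreducible class to be close to rank one. In \S\ref{surface} we build a similar representation for surfaces.

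In \S\ref{models} we show that any representation with these properties has an analytic drift. Theorem~\ref{main} then follows from Theorems~\ref{series}, \ref{freethm} and \ref{surfthm}, together with the reduction in \S\ref{punct}. The outline of \S\ref{models}, a gap between the first two exponents followed by contraction in the mean, is that of Guivarc'h and Raugi \cite{GR}, Le Page \cite{LeP} and Peres \cite{Per}. Since our spaces are infinite dimensional, we replace compactness of projective space by Schottky sets, an idea taken from \cite{AMS} and \cite{Gou2}.

Theorem~\ref{reducible} is proved in \S\ref{redsec}. In \S\ref{counter} we show that analyticity fails for general hyperbolic metrics, even on a free group. We do not obtain an analog of Theorem~\ref{reducible} for $\Out(F_n)$, and our methods say nothing about the asymptotic entropy of the walk.

\section{Preliminaries}
\subsection{Linear algebra and operators of rank one}
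Operators act on the right, so $gh$ means first $g$ and then $h$. If $P$ has rank one, then for all operators $g,h$,
\begin{equation}\label{rankone}
\|gPh\|\,\|P\|=\|gP\|\,\|Ph\|.
\end{equation}
Let $E$ be a real Banach space of dimension at least two. An operator $g$ acts on bounded alternating bilinear forms on $E$, sending $B$ to the form $(v,w)\mapsto B(vg,wg)$. Let $W(g)$ be the norm of this action. The function $W$ is submultiplicative, norm continuous and homogeneous of degree two. It vanishes on operators of rank one and satisfies $W(g)\le\|g\|^2$ and $W(1)=1$.

For invertible $g$ and $h$ put
\[
\kappa(g)=\|g\|\,\|g^{-1}\|,\qquad
D(g,h)=\log\frac{\|g\|\,\|h\|}{\|gh\|},\qquad
u(g)=\log\frac{\|g\|^2}{W(g)} .
\]
We call $D$ the \emph{loss} and $u$ the \emph{gap}. Submultiplicativity gives
\begin{gather}
0\le D(g,h)\le\min\{\log\kappa(g),\log\kappa(h)\},\qquad 0\le u(g)\le2\log\kappa(g),\label{trivial}\\
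u(gh)\ge u(g)+u(h)-2D(g,h).\label{super}
\end{gather}

The next lemma upgrades weak convergence to convergence in norm.

\begin{lemma}\label{prox}
Let $T$ be a bounded operator on a Banach space $Q$. Suppose there is a constant $C$ such that each power $T^m$ has norm at most $C$ on some closed subspace of finite codimension. Let $E=Q_1/Q_0$, where $Q_0\subset Q_1$ are closed invariant subspaces, and assume that $\|T^m\|_E=O(\lambda^m)$ with $\lambda>1$.

Let $\mathcal F\subset E^*$ separate points, and let $w$ be a nonzero function on $\mathcal F$. Suppose that for all $v$ in a set with dense span in $E$,
\begin{equation}\label{weak}
\lambda^{-m}f(vT^m)\to c(v)\,w(f)\qquad\text{for all } f\in\mathcal F,
\end{equation}
where $c$ is not identically zero. Then $\lambda^{-m}T^m$ converges in norm on $E$ to an operator of rank one.
\end{lemma}

\begin{proof}
Complexify. The essential spectral radius of $T$ is $\lim b_m^{1/m}$, where $b_m$ is the infimum of the norms of $T^m$ on closed subspaces of finite codimension \cite{LS}. It is therefore at most $1$. So the resolvent is meromorphic on $\{|\zeta|>1\}$, with principal parts of finite rank. It preserves $Q_0$ and $Q_1$ for large $|\zeta|$, hence throughout this region, and so the same description holds on $E$. As $\lambda^{-m}T^m$ is bounded on $E$, we get
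\[
\lambda^{-m}T^m=\sum_\zeta\zeta^m\Pi_\zeta+o(1)
\]
in norm. Here the sum is finite, $|\zeta|=1$, and $\Pi_\zeta$ projects onto the eigenspace of $\lambda\zeta$.

Boundedness also extends \eqref{weak} to all $v\in E$. For an eigenvector $v$ with eigenvalue $\lambda\zeta$ it reads $\zeta^mf(v)\to c(v)w(f)$. Thus $\zeta=1$ and $f(v)=c(v)w(f)$ for all $f\in\mathcal F$. So only $\Pi_1$ occurs, and its rank is at most one. It is nonzero because $c$ and $w$ are nonzero.
\end{proof}

\subsection{Independent elements}\label{indep}
The group $\Mod(S)$ acts on the curve graph, and $\Out(F_n)$ acts on the free factor graph. Both graphs are hyperbolic. The loxodromic elements are exactly the pseudo-Anosov, respectively the fully irreducible, classes (\cite{MM}, \cite{BF}). Two such classes are \emph{independent} if their fixed sets in the boundary of the graph are disjoint. For mapping classes this means that they have no invariant lamination in common.

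A semigroup containing two independent elements $\phi,\psi$ contains infinitely many pairwise independent ones. Indeed, by the usual ping-pong argument $\phi^j\psi^j$ is loxodromic for large $j$. Its two fixed points converge to the attracting point of $\phi$ and the repelling point of $\psi$. It fixes neither of these limits, so a subsequence is pairwise independent.

\medskip
\noindent\textbf{Conventions:} We write $X\asymp Y$ when $X/Y$ lies between two positive constants. The random steps are $\omega_1,\omega_2,\dots$, so that $Z_k=\omega_1\cdots\omega_k$ and $Z_0=1$. A word $s$ in the alphabet $A$ also denotes the corresponding product in $G$, and $p(s)$ is the product of the probabilities of its letters.

\section{Linear models and their drift}\label{models}
A \emph{linear model} of $G$ consists of an action of $G$ by bounded operators on a real Banach space $E$ of dimension at least two, a vector $v_0\in E$, and a functional $f_0\in E^*$, such that
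\begin{equation}\label{model}
N(g):=f_0(v_0g)\ \asymp\ \|g\|\ \asymp\ e^{d(g)}\qquad\text{for } g\in G.
\end{equation}
An element $\phi$ is \emph{proximal} if, for some $\lambda>0$, the operators $\lambda^{-m}\phi^m$ converge in norm to an operator $P_\phi$ of rank one. Two proximal elements $\phi,\psi$ are \emph{transverse} if there is $c>0$ such that for all $g\in G$,
\begin{equation}\label{transverse}
\|gP_\phi\|+\|gP_\psi\|\ge c\|g\|\quad\text{and}\quad \|P_\phi g\|+\|P_\psi g\|\ge c\|g\|.
\end{equation}

Throughout this section we fix a linear model and a positive probability vector satisfying \eqref{moment}, so that $\Ex\,\kappa(\omega_1)^\tau<\infty$. We assume that the semigroup generated by the $g_a$ contains infinitely many pairwise transverse proximal elements.

\subsection{The loss in a random product}
We begin with a Schottky property.

\begin{lemma}\label{schottky}
For every $r$ there are words $s_1,\dots,s_r$ of a common length and a constant $K$ with the following property. For any $g,h\in G$, all but at most two indices $i$ satisfy $\|gs_ih\|\ge e^{-K}\|g\|\,\|h\|$.
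\end{lemma}

\begin{proof}
Take pairwise transverse $\phi_1,\dots,\phi_r$ in the semigroup, with limit operators $P_i$. Let $2c$ be a constant for which \eqref{transverse} holds for all pairs. At most one $i$ has $\|gP_i\|<c\|g\|$, and at most one has $\|P_ih\|<c\|h\|$. For the others, \eqref{rankone} gives $\|gP_ih\|\ge c^2\|g\|\,\|h\|/\|P_i\|$.

Now let $s_i=\phi_i^{m_i}$. Choose the exponents so that these words have the same length and $\|\lambda_i^{-m_i}s_i-P_i\|\le c^2/(2\|P_i\|)$.
\end{proof}

A maximum principle now shows that large losses are unlikely. Put
\[
M(R)=\sup\{\Pb(D(h,Z_k)>R):\ h\in G,\ k\ge0\}.
\]

\begin{lemma}\label{tight}
We have $M(R)\to0$ as $R\to\infty$. The same holds with $D(Z_k,h)$ in place of $D(h,Z_k)$.
\end{lemma}

\begin{proof}
Let $M$ be the limit of the nonincreasing function $M(R)$. Fix $r$, and take the words of Lemma~\ref{schottky}, of length $m$. For $k\le m$, the probability $\Pb(D(h,Z_k)>R)$ tends to zero uniformly in $h$, by \eqref{trivial}.

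For $k>m$ write $Z_k=Z_mZ'$. For a word $s$ of length $m$ put $\pi_s=\Pb(D(h,sZ')>R)$. Since $D(h,sZ')\le D(hs,Z')+\log\kappa(s)$, we have
\[
\pi_s\le M(R-\log\kappa(s)).
\]
Suppose $R\ge K+\max_i\log\|s_i\|$. For each value of $Z'$, at most two indices $i$ have $D(h,s_iZ')>R$. So $\sum_i\pi_{s_i}\le2$, and some $\pi_{s_i}$ is at most $2/r$. Hence
\[
\Pb(D(h,Z_k)>R)=\sum_sp(s)\pi_s\le\max_i\Big(\frac{2p(s_i)}{r}+\sum_{s\ne s_i}p(s)\,M(R-\log\kappa(s))\Big).
\]
Take the supremum over $h$ and $k$, and let $R\to\infty$. By dominated convergence, $M\le 2p(s_i)/r+(1-p(s_i))M$ for some $i$. As $p(s_i)>0$, this gives $M\le2/r$. Since $r$ was arbitrary, $M=0$.

The second statement is proved in the same way, conditioning on the last $m$ letters.
\end{proof}

The following consequence is a form of Ottaviani's inequality.

\begin{lemma}\label{maximal}
There is $R$ such that for all $h\in G$ and $j\ge0$,
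\[
\Pb(D(Z_j,h)\le R)\ge\tfrac12\quad\text{and}\quad\Pb\big(D(h,Z_k)\le R\text{ for all }k\big)\ge\tfrac12 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{tight}, choose $R$ so that the first inequality holds and $M(R/2)\le1/3$. Let $t$ be the first time with $D(h,Z_t)>R$. The identity
\[
D(h,gg')+D(g,g')=D(h,g)+D(hg,g')
\]
shows that $D(h,Z_k)\ge D(h,Z_t)-D(Z_t,\omega_{t+1}\cdots\omega_k)$ when $t\le k$. Given $t$ and the first $t$ steps, the last loss is at most $R/2$ with probability at least $2/3$. Therefore
\[
\tfrac23\,\Pb(t\le k)\le\Pb(D(h,Z_k)>R/2)\le\tfrac13 .
\]
Now let $k\to\infty$.
\end{proof}

\subsection{The growth of the gap}
\begin{lemma}\label{linear}
There is $\delta>0$ such that $\Ex\,u(Z_k)\ge\delta k$ for all large $k$.
\end{lemma}

\begin{proof}
Take $R$ from Lemma~\ref{maximal}, and a proximal element $\phi$ of the semigroup. The operators $T_m=\phi^m/\|\phi^m\|$ converge to an operator of rank one and norm one. Hence $u(\phi^m)\to\infty$. Also, by \eqref{rankone},
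\[
\|gT_mh\|\ge\|gT_m\|\,\|T_mh\|-\epsilon_m\|g\|\,\|h\|,
\]
where $\epsilon_m\to0$ does not depend on $g$ or $h$. Fix $s=\phi^m$, a word of length $l$ say, with $\epsilon_m\le e^{-2R}-e^{-2R-1}$ and $u(s)\ge4R+3$. If $D(g,s)\le R$ and $D(s,h)\le R$, then $\|gsh\|\ge e^{-2R-1}\|g\|\,\|s\|\,\|h\|$, and so
\begin{equation}\label{gain}
u(gsh)\ge u(g)+u(s)+u(h)-4R-2\ge u(g)+1 .
\end{equation}

Call $j\in\{0,l,2l,\dots\}$ \emph{good} if
\begin{itemize}
\item $D(Z_j,s)\le R$,
\item the steps $j+1,\dots,j+l$ spell $s$, and
\item $D(s,\omega_{j+l+1}\cdots\omega_i)\le R$ for all $i\ge j+l$.
\end{itemize}
These conditions are independent, so $j$ is good with probability at least $p(s)/4$. If $j$ is good, then \eqref{gain} gives $u(Z_i)\ge u(Z_j)+1$ for all $i\ge j+l$. Thus $u(Z_k)$ is at least the number of good $j\le k-l$, and $\Ex\,u(Z_k)\ge\lfloor k/l\rfloor\, p(s)/4$.
\end{proof}

\begin{proposition}\label{decay}
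For every sufficiently small $t>0$ there are $C$ and $\theta<1$ such that $\Ex\,e^{-tu(Z_k)}\le C\theta^k$ for all $k$.
\end{proposition}

\begin{proof}
By \eqref{trivial}, $D(h,Z_k)\le\sum_{i\le k}\log\kappa(\omega_i)$, and this sum has $L^2$ norm at most $C_1k$. The Cauchy--Schwarz inequality gives, for every $R>0$,
\[
\Ex\,D(h,Z_k)\le R+C_1k\,M(R)^{1/2}.
\]
By Lemma~\ref{tight}, $\sup_h\Ex\,D(h,Z_k)=o(k)$. By Lemma~\ref{linear} we may therefore fix $m$ so that $X_h=u(Z_m)-2D(h,Z_m)$ has mean at least $1$ for all $h\in G$.

By \eqref{trivial}, $|X_h|\le2\log\kappa(Z_m)$, which has an exponential moment. So for small $t$, uniformly in $h$,
\[
\Ex\,e^{-tX_h}\le1-t+C_2t^2\le1-t/2 .
\]
Conditioning on $Z_k=h$ and using \eqref{super}, we get $\Ex\,e^{-tu(Z_{k+m})}\le(1-t/2)\,\Ex\,e^{-tu(Z_k)}$. Since $u\ge0$, the result follows.
\end{proof}

\subsection{A series for the drift}
\begin{theorem}\label{series}
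Under the assumptions of this section, the conclusion of Theorem~\ref{main} holds.
\end{theorem}

\begin{proof}
Put $\Delta_1=\log(N(\omega_1)/N(1))$. For $k\ge2$ write $a=\omega_1$, $g=\omega_2\cdots\omega_{k-1}$ and $b=\omega_k$, and put
\[
\Delta_k=\log\frac{N(agb)\,N(g)}{N(ag)\,N(gb)} .
\]
The numerator minus the denominator is $B(v_0ag,v_0g)$, where $B$ is the alternating form $B(v,w)=f_0(vb)f_0(w)-f_0(v)f_0(wb)$. So this difference has absolute value at most $C\|a\|\,\|b\|\,W(g)$. By \eqref{model}, the numerator and the denominator are both at least $c\|g\|^2/(\|a^{-1}\|\,\|b^{-1}\|)$. Hence
\[
|\Delta_k|\le\log\big(1+C'\kappa(a)\kappa(b)e^{-u(g)}\big).
\]
Take $t\le\min\{\tau,1\}$ as in Proposition~\ref{decay}. We have $\log^2(1+x)\le C_tx^t$ for $x\geq0$, and $a,g,b$ are independent. It follows that
\begin{equation}\label{l2}
\Ex\,\Delta_k^2\le C''\theta^k .
\end{equation}

Regard $\Delta_k$ as a function on $A^k$, and define
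\[
F_k(z)=\sum_{(a_1,\dots,a_k)\in A^k}z_{a_1}\cdots z_{a_k}\,\Delta_k(a_1,\dots,a_k).
\]
Let $\|z\|^2=\sum_a|z_a|^2/p_a$. By Cauchy--Schwarz and \eqref{l2}, $F_k$ is a continuous polynomial on the Hilbert space with this norm, and $|F_k(z)|^2\le C''\theta^k\|z\|^{2k}$. On $U_\epsilon$ we have $\|z\|^2=1+\|z-p\|^2<1+\epsilon$. So if $(1+\epsilon)\theta<1$, the series $F=\sum_kF_k$ converges uniformly on $U_\epsilon$ to a bounded holomorphic function.

Finally, let $z\in U_\epsilon$ be a probability vector. Let $L_k$ be the mean of $\log N(Z_k)$ for the walk with law $z$, which is finite by Cauchy--Schwarz. Then $F_1(z)=L_1-L_0$, and $F_k(z)=L_k-2L_{k-1}+L_{k-2}$ for $k\ge2$. Thus $L_k-L_{k-1}\to F(z)$, and so $L_k/k\to F(z)$. By \eqref{model}, $F(z)=\Lambda(z)$.
\end{proof}

\begin{remark}
The proof also shows that the differences $L_k-L_{k-1}$ converge to the drift exponentially fast.
\end{remark}

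\section{The model for free groups}\label{free}
Fix a basis $x_1,\dots,x_n$ of $F_n$, and let $|x|$ denote word length. Let $T_0$ be the Cayley tree. We write $\ell_T$ for the translation length function of an $F_n$-tree $T$, so $\ell_{T_0}$ is cyclically reduced length. The group $\Out(F_n)$ acts on trees on the right, with $\ell_{Tg}=\ell_T\circ g$.

Take the rose $T_0/F_n$ as base point. Then $e^{d(g)}$ is the least Lipschitz constant of a self-map of the rose representing $g$. By White's theorem \cite[Proposition 3.15]{FM}, it equals the maximum of $\ell_{T_0}(gc)/\ell_{T_0}(c)$ over the set $\mathcal C$ of conjugacy classes of the elements $x_i$ and $x_ix_j^{\pm1}$, $i<j$. Note that all these classes are primitive.

\subsection{From incidence matrices to almost additive functions}
\begin{example}
Let $\phi(x)=xy$ and $\phi(y)=y$. Let $n_s(w)$ count the occurrences of $s^{\pm1}$ in a reduced word $w$. Then
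\[
|\phi(w)|=2n_x(w)+n_y(w)-2n_{xy^{-1}}(w).
\]
The first two terms come from the incidence matrix, and the third is the cancellation. This last function is not additive on reduced products, but its failure to be additive is bounded.
\end{example}

Let $Q$ be the space of functions $q:F_n\to\R$ for which
\[
\|q\|=\max\Big\{\max_{|x|=1}|q(x)|,\ \sup_{|xy|=|x|+|y|}|q(xy)-q(x)-q(y)|\Big\}
\]
is finite. Functions of this kind are familiar from the counting quasimorphisms of Brooks \cite{Bro}; see \cite{CCCR} for their study on subshifts. Induction on length gives
\begin{equation}\label{eval}
|q(x)|\le(2|x|+1)\|q\|,
\end{equation}
and it follows that $Q$ is a Banach space.

Let $\phi\in\Aut(F_n)$ and $L=\max_i|\phi(x_i)|$. If the product $xy$ is reduced, we can write $\phi(x)=x'c$, $\phi(y)=c^{-1}y'$ and $\phi(xy)=x'y'$ with all three products reduced. The bounded cancellation lemma, in the form of \cite[Lemma 3.1]{BFH}, says that $|c|\le nL$. Applying the definition of $\|q\|$ to these three products gives the basic estimate
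\begin{equation}\label{LY}
\|q\circ\phi\|\le3\|q\|+2\max_{|c|\le nL}|q(c)| .
\end{equation}
By \eqref{eval}, $\phi$ acts on $Q$ with norm at most $4nL+5$. It has norm at most $3$ on the functions vanishing on the ball of radius $nL$, and these form a closed subspace of finite codimension.

For $q\in Q$, the limit $\bar q(x)=\lim q(x^m)/m$ exists. For cyclically reduced $x$ this follows from almost additivity, and conjugating $x$ changes $q(x^m)$ by an amount bounded independently of $m$. So $\bar q$ is a function of conjugacy classes, and $|\bar q(c)|\le2\ell_{T_0}(c)\|q\|$.

Let $\bar Q=\{\bar q:q\in Q\}$, with the quotient norm. Since $\overline{q\circ\phi}=\bar q\circ\phi$, the group $\Out(F_n)$ acts on the Banach space $\bar Q$. Word length lies in $Q$, so $v_0:=\ell_{T_0}$ lies in $\bar Q$. Let $E$ be the closed span of the orbit of $v_0$, and let $f_0(v)=\sum_{c\in\mathcal C}v(c)$.

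\begin{proposition}\label{freemodel}
The triple $(E,v_0,f_0)$ is a linear model of $\Out(F_n)$.
\end{proposition}

\begin{proof}
The orbit of $v_0$ does not lie on a line. We have $N(g)=\sum_{c\in\mathcal C}\ell_{T_0}(gc)\asymp e^{d(g)}$ by White's theorem, and clearly $N(g)\le C\|g\|$.

Take an optimal self-map of the rose representing $g$, and slide the image of the vertex to the vertex. This gives a representative $\phi$ of $g$ with $L\le e^{d(g)}+1$. Hence $\|g\|\le4nL+5\le C'e^{d(g)}$.
\end{proof}

\subsection{The action of fully irreducible classes}
We recall three facts. Let $\overline{cv}_n$ be the space of nontrivial minimal very small $F_n$-trees, whose projectivization is compact. Let $\eta_c$ be the geodesic current of a conjugacy class $c$. Let $\mathcal M$ be the closure of the set of nonnegative multiples of the $\eta_c$ with $c$ primitive.

\begin{enumerate}
\item[(F1)] If $\phi$ is fully irreducible with stretch factor $\lambda>1$, there is a tree $T_\phi\in\overline{cv}_n$ with $T_\phi\phi=\lambda T_\phi$ and the following property. For every free simplicial $T\in\overline{cv}_n$, the functions $\lambda^{-m}\ell_T\circ\phi^m$ converge pointwise to a positive multiple of $\ell_{T_\phi}$ (\cite[\S3]{BFH}, \cite{LL}).

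\item[(F2)] There is a continuous pairing $\langle T,\eta\rangle\ge0$ between $\overline{cv}_n$ and currents, homogeneous in $T$ and linear in $\eta$. It satisfies $\langle T,\eta_c\rangle=\ell_T(c)$ and $\langle Tg,\eta\rangle=\langle T,g\eta\rangle$ \cite{KL}. Every nonzero current has a multiple in the compact set $\{\eta:\langle T_0,\eta\rangle=1\}$.

\item[(F3)] The boundary of the free factor graph is equivariantly identified with the set of arational trees, taken modulo equality of dual laminations. The trees $T_\phi$ and $T_{\phi^{-1}}$ are arational and represent the fixed points of $\phi$. If $T$ is arational, $U\in\overline{cv}_n$, and $\langle T,\eta\rangle=\langle U,\eta\rangle=0$ for some nonzero $\eta\in\mathcal M$, then $U$ is arational and represents the same boundary point as $T$ (\cite{BR}, in particular Theorems 1.1 and 4.4).
\end{enumerate}

\begin{theorem}\label{freethm}
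In the model of Proposition~\ref{freemodel}, fully irreducible classes are proximal, and independent ones are transverse.
\end{theorem}

\begin{proof}
Let $\phi$ be fully irreducible. By (F1), $\|\phi^m\|\asymp N(\phi^m)=O(\lambda^m)$. Apply Lemma~\ref{prox} to a representative of $\phi$ acting on $Q$, taking for $\mathcal F$ the evaluations at conjugacy classes. The hypothesis on powers holds with $C=3$ by \eqref{LY}. The convergence \eqref{weak} holds on the orbit of $v_0$ by (F1). So $\phi$ is proximal.

Put $\eta_0=\sum_{c\in\mathcal C}\eta_c$, so that $N(gh)=\langle T_0g,h\eta_0\rangle$. If all $x_i$ and $x_ix_j$ are elliptic in a tree, then $F_n$ fixes a point of it. Hence $\langle T,\eta_0\rangle>0$ for all $T\in\overline{cv}_n$.

Choose $c\in\mathcal C$ with $\ell_{T_\phi}(c)>0$. By (F1) and (F2), a subsequence of $\lambda^{-m}\phi^m\eta_c$ converges to a nonzero current $\eta_\phi\in\mathcal M$. Since $\phi$ contracts $T_{\phi^{-1}}$, we have $\langle T_{\phi^{-1}},\eta_\phi\rangle=0$. Apply \eqref{model} to $\phi^mg$ and to $g\phi^m$, divide by $\lambda^m$, and pass to the limit. This gives $c_\phi>0$ such that for all $g$,
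\begin{equation}\label{limits}
\|P_\phi g\|\ge c_\phi\langle T_\phi,g\eta_0\rangle,\qquad \|gP_\phi\|\ge c_\phi\langle T_0g,\eta_\phi\rangle .
\end{equation}

Now let $\psi$ be independent of $\phi$. By (F3), no nonzero $\eta\in\mathcal M$ has zero pairing with both $T_\phi$ and $T_\psi$. By compactness there is $c_1>0$ with
\[
\langle T_\phi,\eta\rangle+\langle T_\psi,\eta\rangle\ge c_1\langle T_0,\eta\rangle\qquad\text{for all }\eta\in\mathcal M .
\]
Similarly, no tree has zero pairing with both $\eta_\phi$ and $\eta_\psi$, because by (F3) it would represent the boundary points of both $T_{\phi^{-1}}$ and $T_{\psi^{-1}}$. So there is $c_2>0$ with
\[
\langle T,\eta_\phi\rangle+\langle T,\eta_\psi\rangle\ge c_2\langle T,\eta_0\rangle\qquad\text{for all }T\in\overline{cv}_n .
\]
Sum the first inequality over the currents $g\eta_c$ with $c\in\mathcal C$, and apply the second to $T_0g$. The right sides become $c_1N(g)$ and $c_2N(g)$. Together with \eqref{limits} and \eqref{model}, this proves \eqref{transverse}.
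\end{proof}

\section{The model for surfaces}\label{surface}
Until \S\ref{punct}, the surface $S$ is closed and carries a fixed hyperbolic metric, which is our base point. A geodesic current is a flip-invariant, $\pi_1(S)$-invariant Radon measure on pairs of distinct points of the circle at infinity. We use the following facts from \cite{Bon}. The space of projective currents is compact, and the intersection number $i$ is continuous. The measured laminations are the currents of zero self-intersection. The Liouville current $\cL$ has the property that $i(\cL,\gamma)$ is the length of $\gamma$. A mapping class acts on the right by pulling back, so $i(\nu g,\gamma)=i(\nu,g\gamma)$.

Fix a finite filling collection $\gamma_0$ of simple closed geodesics, and put $N(g)=i(\cL,g\gamma_0)$. By compactness, $i(\nu,\alpha)\le C\,i(\nu,\gamma_0)\,i(\cL,\alpha)$ for all currents $\nu$ and $\alpha$. Taking $\nu=\cL g$, we see that $N(g)$ is comparable to the largest factor by which $g$ stretches a simple closed curve.

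Kerckhoff's formula \cite{Ker} says that $e^{d(g)}$ is the corresponding largest factor for the square root of extremal length. On our fixed surface the two kinds of length are comparable, by compactness of the space of projective measured laminations. Hence
\begin{equation}\label{teich}
N(g)\asymp e^{d(g)} .
\end{equation}
The same comparison shows that Thurston's metric gives the same drift as the Teichm\"uller metric (compare \cite{CR}).

\subsection{Additive functions on boxes}
A \emph{box} is a product $I\times J$ of two nondegenerate arcs of the circle with disjoint closures. The arcs may or may not contain their endpoints. The mass $\cL(I\times J)$ is a function of the cross-ratio of the four endpoints, and it determines them up to isometry. So for each $M\ge1$, the quadruples of endpoints of the boxes with $1\le\cL(B)\le M$ form a compact set modulo $\pi_1(S)$.

Let $Q$ now be the space of $\pi_1(S)$-invariant real functions $\nu$ on boxes which are additive when $I$ or $J$ is cut into two arcs, and for which
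\[
\|\nu\|=\sup\{|\nu(B)|:\cL(B)\le1\}
\]
is finite. Similar suprema are used to define bounded currents in \cite{BS}. Cutting $I$ into pieces gives
\begin{equation}\label{cut}
|\nu(B)|\le(\cL(B)+1)\|\nu\|
\end{equation}
for every box $B$, and so $Q$ is a Banach space.

A box of mass at most one is contained in a box of mass one. It therefore has a $\pi_1(S)$-translate in a fixed compact set. By compactness of projective currents, every current $\nu$ belongs to $Q$, and
\begin{equation}\label{positive}
\|\nu\|\le C\,i(\nu,\gamma_0).
\end{equation}

Mapping classes act by $(\nu g)(B)=\nu(gB)$, using any lift of $g$ to the circle. Let $v_0=\cL$, and let $E$ be the closed span of its orbit. The axis of a closed geodesic $\gamma$ divides the circle into two open arcs, and $i(\nu,\gamma)$ is the mass of the box formed by one of them and a fundamental domain for $\gamma$ in the other. So by \eqref{cut}, $i(\cdot,\gamma_0)$ extends to a bounded functional $f_0$ on $Q$. It satisfies $f_0(v_0g)=N(g)$.

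\begin{proposition}\label{surfmodel}
The triple $(E,v_0,f_0)$ is a linear model of $\Mod(S)$. Each $g\in\Mod(S)$ is bounded on $Q$, and has norm at most $4$ on a closed subspace of finite codimension.
\end{proposition}

\begin{proof}
If $\cL(B)\le1$, then $\cL(gB)\le\|\cL g\|\le CN(g)$ by \eqref{positive}. By \eqref{cut}, $g$ has norm at most $CN(g)+1$ on $Q$. Together with \eqref{teich} and the inequality $N(g)\le\|f_0\|\,\|v_0\|\,\|g\|$, this gives \eqref{model}. The orbit of $\cL$ does not lie on a line, so $\dim E\ge2$.

Put $M=CN(g)+1$. For a box $B$ with $1\le\cL(B)\le M$, choose a closed box $B'$ in its interior with $\cL(B\setminus B')<1$. The same $B'$ serves for all boxes whose endpoints are close to those of $B$. By compactness, finitely many boxes $B'$ and their $\pi_1(S)$-translates serve for all such $B$.

Suppose that $\nu$ vanishes on these finitely many boxes. Each $B\setminus B'$ is cut into four boxes of mass less than one. So $|\nu(B)|\le4\|\nu\|$ whenever $\cL(B)\le M$, and thus $\|\nu g\|\le4\|\nu\|$.
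\end{proof}

\subsection{The action of pseudo-Anosov classes}
Let $\phi$ be pseudo-Anosov with dilatation $\lambda$. Its invariant measured laminations $F^\pm_\phi$ can be normalized so that
\begin{equation}\label{thurston}
\lambda^{-m}\phi^m\alpha\to i(\alpha,F_\phi^-)\,F_\phi^+
\end{equation}
for every simple closed curve $\alpha$. They are minimal, filling and uniquely ergodic \cite[Expos\'es 9 and 12]{FLP}. In particular, a current having zero intersection with one of them is a multiple of it.

\begin{theorem}\label{surfthm}
In the model of Proposition~\ref{surfmodel}, pseudo-Anosov classes are proximal, and independent ones are transverse.
\end{theorem}

\begin{proof}
Let $\nu=\cL g$. By \eqref{thurston}, for every simple closed curve $\alpha$,
\[
i(\lambda^{-m}\nu\phi^m,\alpha)\to i(\nu,F^+_\phi)\,i(F_\phi^-,\alpha).
\]
So $N(\phi^m)=O(\lambda^m)$, and the currents $\lambda^{-m}\nu\phi^m$ stay in a compact set. Their self-intersections tend to zero, so every limit is a measured lamination. A measured lamination is determined by its intersections with simple curves, and therefore
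\[
\lambda^{-m}\nu\phi^m\to i(\nu,F_\phi^+)\,F_\phi^-
\]
as currents. The limit has no atoms, and only finitely many of its leaves end at a given point of the circle. It thus gives zero mass to the boundary of each box, and the convergence holds on each box. Lemma~\ref{prox}, with $\mathcal F$ the evaluations at boxes, now shows that $\phi$ is proximal.

Passing to the limit in \eqref{model} gives
\[
\|P_\phi g\|\asymp i(F_\phi^-,g\gamma_0),\qquad\|gP_\phi\|\asymp i(\cL g,F^+_\phi).
\]
If $\psi$ is independent of $\phi$, each of $F^-_\phi+F^-_\psi$ and $F^+_\phi+F^+_\psi$ has positive intersection with every nonzero current. By compactness,
\[
i(F_\phi^-+F_\psi^-,g\gamma_0)\asymp i(\cL,g\gamma_0),\qquad i(\cL g,F_\phi^++F_\psi^+)\asymp i(\cL g,\gamma_0).
\]
Both right sides equal $N(g)$, which proves \eqref{transverse}.
\end{proof}

\subsection{The case of punctured surfaces}\label{punct}
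Suppose that $S$ has punctures. By residual finiteness, $\pi_1(S)$ has a characteristic subgroup of finite index which contains neither the simple loops around the punctures nor their squares. Fill in the punctures of the corresponding cover. The result is a closed surface $\tilde S$, branched with local degree at least three over every puncture. By the Riemann--Hurwitz formula its genus is at least two.

Each $g_a$ has a lift $\tilde g_a\in\Mod(\tilde S)$. Quadratic differentials with at most simple poles at the punctures lift to holomorphic ones. Hence Teichm\"uller maps lift to Teichm\"uller maps, and the cover induces an isometric embedding of Teichm\"uller spaces. For the same reason, independent pseudo-Anosov classes lift to independent pseudo-Anosov classes.

The family $(\tilde g_a)$ is therefore non-elementary, satisfies \eqref{moment}, and has the same function $\Lambda$. This completes the proof of Theorem~\ref{main}.

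\subsection{The reducible case}\label{redsec}
\begin{proof}[Proof of Theorem~\ref{reducible}]
Let $H$ be the group generated by the $g_a$. By Ivanov's structure theory \cite{Iva}, there are a subgroup $H_0$ of finite index and a possibly empty multicurve $\sigma$ with the following properties. The group $H_0$ preserves each curve of $\sigma$ and each component $Y$ of $S\setminus\sigma$. Its image in $\Mod(Y)$ is trivial, or is generated by one pseudo-Anosov class, or is non-elementary. Let $d_Y(g)$ be the displacement of a base point in the Teichm\"uller space of $Y$.

By Minsky's product regions theorem \cite[Theorem 6.1]{Min}, for $g\in H_0$ the number $d(g)$ is within a constant of the maximum of the $d_Y(g)$ and the $\log(1+t_\gamma(g))$, $\gamma\in\sigma$. Here $t_\gamma(g)$ is the displacement of a base point in the annular complex of $\gamma$, so it grows at most linearly with word length. Thus if $g\in H_0$ is a product of $k$ generators,
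\begin{equation}\label{product}
d(g)=\max_Yd_Y(g)+O(\log(2+k)).
\end{equation}

Let $A'$ be the set of nonempty words which lie in $H_0$ and have no proper nonempty prefix in $H_0$. These words generate $H_0$ as a semigroup. The walk on the cosets of $H_0$ is an irreducible finite Markov chain with uniform stationary law. So the first return time $\rho$ to $H_0$ has an exponential tail and has mean $[H:H_0]$.

Let $\Lambda_Y(p)$ be the drift for $d_Y$ of the family $A'$ with the weights $p(w)$. By \eqref{product}, the subadditive ergodic theorem and the law of large numbers,
\[
\Lambda(p)=\frac{1}{[H:H_0]}\max_Y\Lambda_Y(p).
\]

Fix $p$. Let $z\in\mathbb C^A$ satisfy $\sum z_a=1$ and $|z_a/p_a-1|<\delta$ for all $a$. Then
\[
\sum_{w\in A'}\frac{|z(w)-p(w)|^2}{p(w)}\le\Ex\big((1+\delta)^\rho-1\big)^2,
\]
which tends to zero with $\delta$. The sum of the $z(w)$ over the words of $A'$ of length at most $k$ differs from $1$ by at most $(1+\delta)^k\Pb(\rho>k)$. So for small $\delta$, the map $z\mapsto(z(w))_{w\in A'}$ takes values in any prescribed set $U_\epsilon$ for the family $A'$. It is holomorphic, being a uniform limit of polynomial maps.

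If the image of $H_0$ in $\Mod(Y)$ is non-elementary, then Theorem~\ref{main} applies, since \eqref{product} and the exponential tail give \eqref{moment}. So $\Lambda_Y$ is analytic. Otherwise $d_Y=|\chi|+O(1)$ for a homomorphism $\chi:H_0\to\R$. In that case $\Lambda_Y$ is the larger of the two analytic functions $\pm\sum_wp(w)\chi(w)$.
\end{proof}

\section{A hyperbolic metric whose drift is not analytic}\label{counter}
The almost additive functions of \S\ref{free} also show that Theorem~\ref{main} has no analog for general actions on hyperbolic spaces.

\begin{theorem}
There is a left-invariant Gromov hyperbolic metric on $F_2=\langle a,b\rangle$, bi-Lipschitz to the word metric, with the following property. The drift of the walk which takes the steps $a$ and $b$ with probabilities $p$ and $1-p$ is not three times differentiable at $p=1/2$.
\end{theorem}

\begin{proof}
Let $Q$ be the space of \S\ref{free} for $F_2$, and let $Q_s$ be the closed subspace of functions with $q(x^{-1})=q(x)$. For $q\in Q_s$ with $\|q\|\le1$, put $|1|_q=0$ and
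\[
|x|_q=5|x|+5+q(x)\qquad\text{for } x\ne1 .
\]
If $c$ is the word cancelled in the product $xy$, then $q(xy)\le q(x)+q(y)+4|c|+5$ by \eqref{eval}. It follows that $|x^{-1}y|_q$ is a metric, and it is bi-Lipschitz to the word metric. Along geodesics of the Cayley tree it is additive up to a bounded error, so it is hyperbolic. Its drift is $5+\Lambda_q(p)$, where
\[
\Lambda_q(p)=\lim_{k\to\infty}\frac{\Ex\,q(Z_k)}{k} .
\]
For each $p$ this is a linear functional of $q\in Q_s$, of norm at most $2$.

Suppose that every $\Lambda_q$ is three times differentiable at $1/2$. The third difference quotients at $1/2$, with step in $(0,1/10)$, are then a pointwise bounded family of continuous functionals on $Q_s$. By the uniform boundedness principle, $|\Lambda_q'''(1/2)|\le C\|q\|$. We show that this is false.

Let $\mathcal W_j$ be the set of words $a^jb\,y\,b$, where $y$ is a positive word of length $2^{j-1}$ not containing $a^j$. By the union bound, at least half of all positive words $y$ of this length qualify. A word of $\mathcal W_j$ contains $a^j$ only as a prefix, and it ends in $b$. So distinct occurrences of such words cannot overlap.

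Given signs $e(w)$, let $q_j=\sum_{w\in\mathcal W_j}e(w)\,n_w$, where $n_w$ counts occurrences of $w^{\pm1}$. Then $q_j\in Q_s$, $\|q_j\|\le1$, and $\Lambda_{q_j}(p)=\sum_we(w)p(w)$.

Let $l=2^{j-1}+j+2$ be the common length of these words. Let $\sigma$ be the number of letters $a$ in $w$ minus the number of letters $b$. The third derivative of $p(w)$ at $1/2$ is
\[
8\cdot2^{-l}\big(\sigma^3-(3l-2)\sigma\big),
\]
and we choose $e(w)$ to make its contribution nonnegative. By the central limit theorem, for large $j$ at least three quarters of all $y$ give $0.1\le|\sigma|/\sqrt l\le1.5$. So at least $2^{l-j-2}/4$ words of $\mathcal W_j$ satisfy $|\sigma^3-(3l-2)\sigma|\ge c\,l^{3/2}$, with $c>0$ independent of $j$. Therefore
\[
\Lambda_{q_j}'''(1/2)\ge c\,2^{-j-1}l^{3/2}\to\infty,
\]
a contradiction.
\end{proof}

\end{document}
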